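# A convergent piecewise flat Ricci flow in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a local, intrinsic system of ordinary differential equations on a triangulated closed $n$-manifold. Its unknowns are the edge lengths and one curvature tensor for each $(n-1)$-simplex. For every $n\ge2$ we prove that it converges to Hamilton's Ricci flow, with error $O(h)$ in the maximum norm for both the metric and the full curvature tensor. This holds on every compact time interval on which the smooth flow exists, on general quasi-uniform meshes, and also after time discretization.

## 1. Introduction

Can the Ricci flow of a closed manifold be approximated by an evolution of piecewise flat metrics on a fixed triangulation?

**Previous results.** In dimension two, Gao, Gawlik and Li [8] recently proved convergence of a semidiscrete finite element method due to Gawlik. For piecewise flat metrics their bound is $O(h\log(1/h))$, in $L^p$ for the metric and in $L^2$ for the Gauss curvature. They also treat higher-order elements.

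For $n\ge3$, edge-length flows were proposed by Miller, McDonald, Alsing, Gu and Yau [13] and by Conboye and Miller [6]. Their agreement with the Ricci flow has been checked on symmetric examples and numerically [5, 6, 12]. Fritz [7] proposed a finite element method for the Ricci–DeTurck flow, whose error analysis is listed as open in [8]. To my knowledge, no discretization on general triangulated manifolds has been proved to converge in any dimension $n\ge3$.

**What is new.** Theorem 1 gives such a discretization in all dimensions. It uses no charts, embedding, background metric or gauge fixing. It needs no symmetry, curvature sign or Delaunay condition. The maximum-norm bound and the fully discrete result go beyond the piecewise flat case of [8] even for $n=2$.

The scheme is new, and I make no claim about the schemes of [6, 7, 13]. As in [8], the curvature is a separate unknown whose initial value is part of the data.

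**Method.** The starting point is the treatment of mean curvature flow in arbitrary codimension by Binz and Kovács [2], which builds on Kovács, Li and Lubich [11]. There the curvature is never computed from the discrete geometry. It solves its own closed parabolic system and drives the geometry through an ODE. Bundle-valued quantities are written in Euclidean components with the help of the tangent projection $\pi$. We use the first idea in the scheme and the second in the proof.

Two difficulties arise beyond [8].

1. The curvature is now a tensor, so its Laplacian involves the connection, and hence the jumps of the piecewise flat metric. We arrange the edge equation so that the jumps of the metric error are driven by the gradient of the curvature error (Lemma 5).
2. Passing from an energy estimate to a pointwise one by an inverse inequality loses $h^{-n/2}$, which a first-order method cannot afford. We prove a discrete Morrey estimate instead (Proposition 6).

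The discrete tensor Laplacian extends the Crouzeix–Raviart one-forms of [14]. Brewin [3] evolved edge lengths together with curvature in numerical relativity. Estimating metric, connection and curvature errors together follows Kotschwar [10]. Proposition 6 uses Campanato's iteration [4] and the compactness method of Avellaneda and Lin [1].

## 2. The discrete flow and the theorem

Let $M$ be a closed connected $n$-manifold, $n\ge 2$. Let $g(t)$, $0\le t\le T$, be a smooth solution of $\partial_tg=-2\,\mathrm{Ric}$. For an inner product $g$ and an algebraic curvature tensor $R$, put
$$\mathrm{Ric}(g,R)_{ik}=R_{ik}=g^{jl}R_{ijkl},\qquad B_{ijkl}=g^{ac}g^{bd}R_{aibj}R_{ckdl},$$
$$Q(g,R)_{ijkl}=2(B_{ijkl}-B_{ijlk}-B_{iljk}+B_{ikjl})-g^{ab}(R_{ajkl}R_{bi}+R_{iakl}R_{bj}+R_{ijal}R_{bk}+R_{ijka}R_{bl}).$$
Hamilton [9, Theorem 7.1] proved that
$$\partial_t\mathrm{Rm}=\Delta \mathrm{Rm}+Q(g,\mathrm{Rm}).\tag{1}$$

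### The scheme

Let $\mathcal T$ be a simplicial complex triangulating $M$. We call its $n$-simplices *cells* and its $(n-1)$-simplices *facets*. Let $V_K$ be the vector space spanned by the edge vectors of a cell $K$.

Squared edge lengths $q=(q_e)$ determine a symmetric form $g_K$ on $V_K$ by $g_K(e,e)=q_e$. We call $q$ *admissible* if every $g_K$ is positive definite. Then volumes $|K|$, $|F|$ and outward unit normals $\nu_{KF}$ are defined. For a facet $F=K\cap K'$, the *unfolding* $U_{K'K}:V_K\to V_{K'}$ is the isometry that fixes the vectors tangent to $F$ and sends $\nu_{KF}$ to $-\nu_{K'F}$.

For each facet $F$, choose either of its two cells and call it $K_F$. The curvature unknown $R_F$ is an algebraic curvature tensor on $V_{K_F}$. For $K\supset F$, let $R_F^K$ equal $R_F$ if $K=K_F$, and its unfolding to $K$ otherwise.

Let $\psi_F^K$ be the affine function on $K$ that equals $1$ at the barycentre of $F$ and $0$ at the barycentres of the other facets. Define the affine tensor field $R^K=\sum_{F\subset K}\psi_F^KR_F^K$. For $F=K\cap K'$ set
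$$(\Delta_qR)_F=-\frac{(n+1)|F|}{|K|+|K'|}\Big(\partial_{\nu_{KF}}R^K+\partial_{\nu_{K'F}}R^{K'}\Big),\tag{2}$$
where the term from the other cell is unfolded to $K_F$. Let $b_e$ be the midpoint of the edge $e$. The **discrete Ricci flow** is
$$\begin{aligned}\dot q_e&=-2\operatorname*{average}_{K\supset e}\ \mathrm{Ric}\big(g_K,R^K(b_e)\big)(e,e),\\ \dot R_F&=(\Delta_qR)_F+Q(g_{K_F},R_F).\end{aligned}\tag{3}$$

### The theorem

A triangulation $\Phi:|\mathcal T|\to M$ is *$(h,\kappa)$-regular* if each cell $K$ can be identified affinely with a Euclidean simplex so that:

- its diameter is at most $h$ and its inradius is at least $h/\kappa$;
- $\Phi|_K$ is a $C^2$ embedding with $|d\Phi|,|d\Phi^{-1}|,|\nabla d\Phi|\le\kappa$ with respect to $g(0)$.

Edgewise subdivision of any smooth triangulation gives such meshes with fixed $\kappa$ and $h\to0$. Norms on $V_K$ refer to this identification.

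Let $x_i$, $x_F$, $y_K$ be the images under $\Phi$ of the vertices and of the barycentres of $F$ and $K$. Let $d_e(t)$ be the $g(t)$-distance between the endpoints of $e$. For $y$ close to $\Phi(K)$, let $L_{K,y}(t):V_K\to T_yM$ be the linear map sending the edge from $i$ to $j$ to $\log_yx_j-\log_yx_i$. Here $\log_y$ is the inverse exponential map of $g(t)$.

**Theorem 1.** *There are $h_0,c_0,C>0$, depending only on the flow $g$ and on $\kappa$, with the following property. Let the triangulation be $(h,\kappa)$-regular with $h\le h_0$, and suppose that at $t=0$*
$$|q_e-d_e^2|\le\kappa h^4,\qquad |R_F-L_{K_F,x_F}^*\mathrm{Rm}(x_F)|\le\kappa h^2\tag{4}$$
*for all $e$ and $F$. Then the solution of (3) exists and is admissible on $[0,T]$. At all these times,*
$$\max_e\Big|\frac{\sqrt{q_e}}{d_e}-1\Big|+\max_F\big|R_F-L_{K_F,x_F}^*\mathrm{Rm}(x_F)\big|\le Ch,\tag{5}$$
$$\max_{F=K\cap K'}\big|L_{K',x_F}\,U_{K'K}\,L_{K,x_F}^{-1}-\mathrm{Id}\big|\le Ch^{3/2}.\tag{6}$$
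*The same holds for the explicit Euler discretization of (3) with step $\tau\le c_0h^2$, interpolated linearly in time.*

**Corollary 2.** *In this setting:*

(a) *$\Phi$ is $(1+Ch)$-bi-Lipschitz from the piecewise flat space $(|\mathcal T|,q(t))$ to $(M,g(t))$.*

(b) *Along any chain of $O(1/h)$ adjacent cells, the parallel transport of $q(t)$ differs by $O(h^{1/2})$ from that of $g(t)$ along the broken geodesic through the points $x_F$.*

(c) *Suppose the smooth flow has a finite maximal time $T_{\max}$. Let $T_h(\Lambda)$ be the supremum of the times up to which the discrete flow exists with $\max_F|R_F|_{g_{K_F}}<\Lambda$. Then, for fixed $\kappa$,*
$$\lim_{\Lambda\to\infty}\limsup_{h\to0}|T_h(\Lambda)-T_{\max}|=0.$$

Below, $h$ is small and "near" means within a fixed multiple of $h$. Constants in $O(\cdot)$ and $\lesssim$ are independent of $h$, $\tau$, $t$ and the mesh.

## 3. Small simplices and consistency

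For $y$ near $\Phi(K)$, let $K_y\subset T_yM$ be the straight simplex with vertices $\log_yx_i$. Let $\xi_F$ and $\xi_e$ be the barycentres of its facets and edges.

**Lemma 3.** *Let $y,y'$ be near $\Phi(K)$.*

(a) *$L_{K,y}$ and its inverse are bounded. The affine map $K\to K_y$ differs from $\log_y\circ\,\Phi$ by $O(h^2)$, and their differentials differ by $O(h)$. If $F=K\cap K'$, then $K_{x_F}$ and $K'_{x_F}$ lie on opposite sides of their common facet.*

(b) *$L_{K,y'}=PL_{K,y}+O(h^2)$, where $P$ is parallel transport from $y$ to $y'$.*

(c) *$\partial_tL_{K,y}$ and $\partial_t^2L_{K,y}$ are $O(h)$, and $\partial_t^2d_e^2=O(h^2)$.*

(d) *With $\tilde e=L_{K,y}e$,*
$$d_e^2=|\tilde e|^2+O(h^4),\qquad \partial_td_e^2=-2\big(\mathrm{Ric}(y)+\nabla_{\xi_e}\mathrm{Ric}\big)(\tilde e,\tilde e)+O(h^4).$$

*Proof.* (a) The map $\log_y\circ\,\Phi|_K$ has bounded second derivatives and a uniformly invertible differential, and $K\to K_y$ is its affine interpolant. This gives the first two assertions. Since $\Phi$ is injective, the differentials of $\Phi|_K$ and $\Phi|_{K'}$ at the barycentre of $F$ send inward directions to opposite sides of $T_{x_F}\Phi(F)$. They do so uniformly transversally, so this survives a perturbation of size $O(h)$.

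(b) On a ball of radius $O(h)$, the differential of the exponential map is parallel transport up to $O(h^2)$. The holonomy around a geodesic triangle of size $O(h)$ is $\mathrm{Id}+O(h^2)$. Hence $\log_{y'}\circ\exp_y$ has differential $P+O(h^2)$. Integrate along the edges of $K_y$.

(c) For every $t$, $\log_y$ vanishes at $y$ and has differential $\mathrm{Id}$ there. So the time derivatives of $\log_yx$ are $O(\operatorname{dist}(x,y)^2)$. Also $d_e^2=|\log_{x_i}x_j|_{g(t)}^2$.

(d) Let $\gamma:[0,1]\to M$ be the geodesic joining the endpoints of $e$, and let $y'=\gamma(1/2)$. Then $L_{K,y'}e=\gamma'(1/2)$ has length $d_e$. By first variation and the midpoint rule,
$$\partial_td_e^2=-2\int_0^1\mathrm{Ric}(\gamma',\gamma')=-2\,\mathrm{Ric}\big(\gamma'(\tfrac12),\gamma'(\tfrac12)\big)+O(h^4).$$
Move from $y'$ to $y$ using (b), whose proof also gives $\log_yy'=\xi_e+O(h^3)$. ∎

Only boundedly many cells are near any point. A small ball minus the $(n-2)$-skeleton is connected, so nearby cells are joined by a chain of boundedly many nearby adjacent cells. For a nonnegative function $f$ on cells, let $\bar f_K$ be its maximum over the cells within distance $C_1h$ of $K$, where $C_1$ is a sufficiently large fixed constant.

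**Moving tensors.** For a covariant tensor $X$ on $V_K$, write $X|_y=(L_{K,y}^{-1})^*X$. For a tensor $X$ at a point near $y$, write $X|_y$ for its parallel transport to $y$. In both cases $(X|_y)|_{y'}=X|_{y'}+O(h^2|X|)$.

**Euclidean components.** Fix a smooth embedding $M\subset\mathbb R^{2n}$, and let $\pi(x):\mathbb R^{2n}\to T_xM$ be the orthogonal projection. For a tensor $X$ at $x$, let $X^\wedge=X(\pi(x)\cdot,\dots,\pi(x)\cdot)$. This is an element of a fixed Euclidean space, and
$$|X^\wedge|\asymp|X|,\qquad (X|_y)^\wedge=X^\wedge+O(h|X|).\tag{7}$$

**Functions on facets.** For $\varphi=(\varphi_F)$ put
$$|\varphi|_K=\max_{F\subset K}|\varphi_F|,\qquad |D\varphi|_K=h^{-1}\max_{F,F'\subset K}|\varphi_F-\varphi_{F'}|.$$
Regard $\varphi^K=\sum_F\varphi_F\psi_F^K$ as an affine function on $K_{y_K}$, with the metric $g(y_K,t)$. Then $|\nabla\varphi^K|\asymp|D\varphi|_K$. Let $\mu_K$ be the volume of $K_{y_K}$, and for $F=K\cap K'$ define
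$$m_F=\frac{\mu_K+\mu_{K'}}{n+1},\qquad N_{KF}=\mu_K\nabla\psi_F^K,\qquad a(u,\varphi)=\sum_K\mu_K\langle\nabla u^K,\nabla\varphi^K\rangle .$$
These quantities depend only on the smooth flow and the mesh. We have $\mu_K=(1+O(h))\operatorname{vol}_{g(t)}\Phi(K)\asymp h^n$ and $|\dot m_F|\lesssim h^n$. The vector $N_{KF}$ is the outward unit normal of a facet of $K_{y_K}$ times its area. Thus
$$\sum_{F\subset K}\varphi_FN_{KF}=\mu_K\nabla\varphi^K,\qquad \sum_{F\subset K}\xi_F\otimes N_{KF}=\mu_K\,g^{-1},\tag{8}$$
the second identity being the divergence theorem for affine functions.

**Lemma 4.** *Let $X$ be a smooth covariant tensor field, and let $\|X\|_{i,K}$ be its $C^i$ norm near $\Phi(K)$. For every scalar $\varphi$,*
$$\begin{aligned}&\Big|\sum_K\sum_{F\subset K}\varphi_F\big((\nabla_{N_{KF}}X)|_{x_F}\big)^\wedge+\sum_Fm_F\varphi_F\big(\Delta X(x_F)\big)^\wedge\Big|\\&\qquad\lesssim h^{n+1}\sum_K\big(\|X\|_{2,K}|D\varphi|_K+\|X\|_{3,K}|\varphi|_K\big).\end{aligned}$$
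*If $X$ is a function, the double sum may be replaced by $a(X_h,\varphi)$, where $(X_h)_F=X(x_F)$.*

*Proof.* Let $N'_{KF}\in T_{x_F}M$ be the outward area-normal of $K_{x_F}$ at the facet $F$. By Lemma 3(a,b),
$$N'_{KF}=-N'_{K'F},\qquad N'_{KF}|_{y_K}=N_{KF}+O(h^{n+1}).$$
We may therefore subtract $\sum_K\sum_{F\subset K}\varphi_F(\nabla_{N'_{KF}}X)^\wedge=0$ from the double sum. By Taylor's formula and (7),
$$\big((\nabla_{N_{KF}}X)|_{x_F}-\nabla_{N'_{KF}}X\big)^\wedge=-\big(\nabla^2_{\xi_F,N_{KF}}X\big)^\wedge+O(h^{n+1}\|X\|_{3,K}).$$

In the main term, replace $\varphi_F$ by its mean $\varphi_K^0$ over the facets of $K$. This costs $O(h^{n+1}\|X\|_{2,K}|D\varphi|_K)$. By (8), what remains is $-\sum_K\mu_K\varphi^0_K(\Delta X(y_K))^\wedge$. This cancels the second sum up to the stated error.

For a function $X$, the double sum equals $\sum_K\mu_K\langle\nabla X(y_K),\nabla\varphi^K\rangle$, and $\nabla X_h^K=\nabla X(y_K)+O(h\|X\|_{2,K})$. ∎

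## 4. The error equations

Let $\eta_K$ be the symmetric form on $V_K$ with $\eta_K(e,e)=q_e-d_e^2$. For $F=K\cap K'$ with $K=K_F$, define
$$j_F=h^{-1}\big(\eta_K|_{x_F}-\eta_{K'}|_{x_F}\big),\qquad w_F=R_F|_{x_F}-\mathrm{Rm}(x_F),\qquad u_F=w_F^\wedge .$$
Thus $\eta$, $j$, $u$ measure the errors in the metric, the connection and the curvature. Put
$$z_K=|\eta_K|+\max_{F\subset K}|j_F|,\qquad A_K=h+z_K+|u|_K,\qquad E_K=A_K+|Du|_K .$$

**Lemma 5.** *Suppose that at some time a solution of (3) satisfies*
$$\max|\eta_K|\le h^{1/2},\qquad\max|j_F|\le1,\qquad\max|u_F|\le1.\tag{9}$$
*Then at that time, for every scalar $\varphi$,*
$$\Big|\sum_Fm_F\dot u_F\varphi_F+a(u,\varphi)\Big|\lesssim\sum_Kh^n\Big[\big(A_K+h^{1/2}|Du|_K\big)|D\varphi|_K+E_K|\varphi|_K\Big].\tag{10}$$
*Moreover,*
$$|\dot\eta_K|+\max_{F\subset K}|\partial_tj_F|\lesssim\bar E_K,\tag{11}$$
$$\max|\dot\eta_K|\lesssim h+\max|\eta_K|+\max|u_F|.\tag{12}$$

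*Proof.* By (9), $A_K\lesssim1$ and the $R_F$ are bounded.

*Step 1: unfolding.* By Lemma 3(d), $g_K|_y=g(y)+\eta_K|_y+O(h^2)$. Hence, for $F=K\cap K'$,
$$g_K|_{x_F}-g_{K'}|_{x_F}=O(h|j_F|+h^2).\tag{13}$$
The map $L_{K',x_F}U_{K'K}L_{K,x_F}^{-1}$ fixes the hyperplane parallel to the common facet. It sends a unit normal for the first metric in (13) to a unit normal for the second. By Lemma 3(a), these normals point to the same side. The unit normal depends smoothly on the metric, so
$$L_{K',x_F}U_{K'K}L_{K,x_F}^{-1}=\mathrm{Id}+O(h|j_F|+h^2)=\mathrm{Id}+O(hA_K).\tag{14}$$
Together with Taylor's formula and $\log_yx_F=\xi_F+O(h^2)$, this gives, for $y$ near $\Phi(K)$,
$$R_F^K|_y=\mathrm{Rm}(y)+\nabla_{\xi_F}\mathrm{Rm}+w_F|_y+O(hA_K).\tag{15}$$

*Step 2: the curvature equation.* Let $G_K(v)$ be the derivative of the affine field $R^K|_{y_K}$ on $K_{y_K}$ in the direction $v$. By (15) and (7),
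$$G_K(v)^\wedge=(\nabla_v\mathrm{Rm})^\wedge+\partial_vu^K+O(A_K|v|).$$
Let $\Theta_K=(g_K|_{y_K})^{-1}g(y_K)=\mathrm{Id}+O(|\eta_K|+h^2)$. The *linear* map $Y_K(v)=G_K(\Theta_Kv)-\nabla_v\mathrm{Rm}$ satisfies
$$Y_K(v)^\wedge=\partial_vu^K+O\big((A_K+h^{1/2}|Du|_K)|v|\big).\tag{16}$$
Since $|F|\nu_{KF}=|K|\operatorname{grad}_{g_K}\psi_F^K$, we have the exact identity
$$\frac{\mu_K}{|K|}\,|F|\,\big(\partial_{\nu_{KF}}R^K\big)\big|_{y_K}=\nabla_{N_{KF}}\mathrm{Rm}+Y_K(N_{KF}).$$
Its right side is $O(h^{n-1}(1+E_K))$.

The ratio $|K|/\mu_K$ is the square root of the determinant of $g_K|_{y_K}$ relative to $g(y_K)$. By (13), it changes by $O(hA_K)$ across $F$. The quotient $(\mu_K+\mu_{K'})/(|K|+|K'|)$ lies between $\mu_K/|K|$ and $\mu_{K'}/|K'|$, so it equals $(1+O(hA_K))\mu_K/|K|$.

Insert these facts and (14) into (2), and apply (7) to the $Y_K$ term. We obtain
$$m_F\big((\Delta_qR)_F|_{x_F}\big)^\wedge=-\sum_{K\supset F}\Big[\big((\nabla_{N_{KF}}\mathrm{Rm})|_{x_F}\big)^\wedge+Y_K(N_{KF})^\wedge+O(h^nE_K)\Big].$$
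The map $Q$ is smooth and commutes with linear isomorphisms. So (1), (3) and Lemma 3(c) give
$$\dot u_F=\big((\Delta_qR)_F|_{x_F}\big)^\wedge-\big(\Delta\mathrm{Rm}(x_F)\big)^\wedge+O(A_{K_F}).$$

Multiply by $m_F\varphi_F$ and sum. Lemma 4 bounds the terms containing $\mathrm{Rm}$ by the right side of (10), because $A_K\ge h$. By linearity and (8), the $Y_K$ terms sum to $-\sum_K\mu_KY_K(\nabla\varphi^K)^\wedge$. Now (16) gives (10).

*Step 3: the edge equation.* Fix a facet $F_0=K_0\cap K_1$. Put $y=x_{F_0}$, $\eta_0=\eta_{K_0}|_y$ and $\bar E=\bar E_{K_0}$. Define the symmetric form
$$\beta=\mathrm{Ric}\big(g(y)+\eta_0,\ \mathrm{Rm}(y)+w_{F_0}\big)-\mathrm{Ric}(y),\qquad |\beta|\lesssim|\eta_{K_0}|+|u_{F_0}|.$$
Let $e$ be an edge of $K_0$ or $K_1$, let $K\supset e$, and let $F\subset K$. Summing differences along a bounded chain of cells, using (13) and (7), gives
$$g_K|_y=g(y)+\eta_0+O(h\bar E),\qquad w_F|_y=w_{F_0}+O(h\bar E).$$
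Interpolation with the $\psi_F^K$ reproduces affine functions. Hence (15) gives
$$R^K(b_e)|_y=\mathrm{Rm}(y)+w_{F_0}+\nabla_{\xi_e}\mathrm{Rm}+O(h\bar E).$$
Since $|\xi_e|\,|\eta_0|\lesssim h\bar E$, taking the trace yields
$$\mathrm{Ric}\big(g_K,R^K(b_e)\big)\big|_y=\mathrm{Ric}(y)+\nabla_{\xi_e}\mathrm{Ric}+\beta+O(h\bar E).$$
The vectors $\tilde e$ and $\xi_e$ do not depend on $K$. By (3) and Lemma 3(d),
$$\partial_t(q_e-d_e^2)=-2\beta(\tilde e,\tilde e)+O(h^3\bar E).$$
On a shape-regular simplex, a symmetric form is bounded by $Ch^{-2}$ times its largest absolute edge value. Therefore
$$\dot\eta_{K_0}|_y=-2\beta+O(h\bar E),\qquad\dot\eta_{K_1}|_y=-2\beta+O(h\bar E).$$
The same $\beta$ occurs in both and cancels in $\partial_tj_{F_0}$. With Lemma 3(c), this proves (11). Since $h\bar E\lesssim h+\max|u_F|$, it also proves (12). ∎

## 5. A discrete Morrey estimate

Extend functions on cells and facets by zero to negative times, and set $g(t)=g(0)$ there. Balls $B(x,r)$ refer to $g(0)$. For a nonnegative function $f_K(t)$ and a centre $(x,s)$, define
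$$[f]_r=\Big(r^{-n-2}\int_{s-r^2}^s\sum_{y_K\in B(x,r)}h^nf_K^2\Big)^{1/2},\qquad \|f\|_t=\sup_{x\in M,\ s\le t,\ h\le r\le1}r^{1/2}[f]_r .$$
For a function $v$ on facets, $[v]_r$ and $[Dv]_r$ refer to $|v|_K$ and $|Dv|_K$. Covering arguments give
$$\|1\|_t\lesssim1,\qquad\|\bar f\|_t\lesssim\|f\|_t,\qquad\int_0^t\sum_Kh^nf_K^2\lesssim\|f\|_t^2.\tag{17}$$
We also have
$$\Big\|\int_0^{\cdot}f\Big\|_t\le\int_0^t\|f\|_s\,ds,\qquad\int_0^tf_K\lesssim h^{-1/2}\|f\|_t.\tag{18}$$
The first is Minkowski's inequality for $\int_0^tf(\cdot-\sigma)\,d\sigma$. For the second, take $r=h$ and $x=y_K$, and sum over time intervals of length $h^2$.

**Proposition 6.** *Fix $\Lambda\ge1$ and a finite-dimensional space of values. Let $u$ be Lipschitz on $[0,t]\subset[0,T]$ with $u(0)=0$. Suppose that at almost every time, for every scalar $\varphi$,*
$$\begin{aligned}&\Big|\sum_Fm_F\dot u_F\varphi_F+a(u,\varphi)\Big|\\&\quad\le\sum_Kh^n\Big[(f_K+\Lambda|u|_K)(|D\varphi|_K+|\varphi|_K)+\Lambda|Du|_K|\varphi|_K\Big].\end{aligned}\tag{19}$$
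*Then, for $h$ small,*
$$\sup_{[0,t]}\max_F|u_F|+\|Du\|_t\le C\|f\|_t .$$
*The constant $C$ and the threshold for $h$ are independent of $t$, $u$ and $f$.*

*Proof. Step 1: global energy estimate.* Test each component of (19) with the same component of $u$. Young's and Gronwall's inequalities and (17) give
$$\int_0^t\sum_Kh^n\big(|u|_K^2+|Du|_K^2\big)\lesssim\|f\|_t^2.\tag{20}$$
This settles the case $\|f\|_t=0$. By scaling, assume from now on that $\|f\|_t=1$.

*Step 2: local energy estimate.* Fix a centre $(x,s)$, and let $r$ and $h/r$ be small. For a constant $c$, put $v=u-c$. We claim that
$$\sup_{[s-r^2/4,\,s]}\Big(r^{-n}\!\!\sum_{y_K\in B(x,r/2)}\!\!h^n|v|_K^2\Big)^{1/2}+r[Dv]_{r/2}\lesssim[v]_r+r|c|+r^{1/2}.\tag{21}$$

Choose a cutoff $0\le\zeta\le1$ with $|\nabla\zeta|\lesssim r^{-1}$ and $|\dot\zeta|\lesssim r^{-2}$. Let it equal $1$ on $B(x,2r/3)\times[s-r^2/4,s]$, and vanish outside $B(x,3r/4)$ and at time $s-r^2$. Test componentwise with $\varphi_F=\zeta(x_F)^2v_F$. With $\zeta_K=\max_{F\subset K}\zeta(x_F)$,
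$$\nabla\varphi^K=\zeta_K^2\nabla v^K+O(r^{-1}\zeta_K|v|_K).$$
Young's inequality therefore gives, for some $c_1>0$,
$$\frac d{dt}\sum_Fm_F\zeta(x_F)^2|v_F|^2+c_1\sum_Kh^n\zeta_K^2|Dv|_K^2\lesssim\sum_{y_K\in B(x,r)}h^n\big(r^{-2}|v|_K^2+|c|^2+f_K^2\big).$$
Integrate, divide by $r^n$, and use $r[f]_r\le r^{1/2}$. This proves (21).

*Step 3: decay.* Define
$$\Psi(r)=\min_c\big([u-c]_r+r^{3/4}|c|\big).$$
We claim that there are $\theta\in(0,1/16)$ and a small $\delta>0$, independent of the mesh, the centre, $t$, $u$ and $f$, such that
$$\Psi(\theta r)\le\theta^{2/3}\Psi(r)+\delta^{-1}r^{1/2}\qquad\text{for }h/\delta\le r\le\delta.\tag{22}$$

Fix $\theta$, to be chosen below. Suppose (22) fails along a sequence of examples with $\delta\to0$. We omit the sequence index. Then $r\to0$ and $h/r\to0$.

Put $\lambda=\Psi(r)$, let $c$ be a minimizer, and set $v=(u-c)/\lambda$. Since $\Psi(\theta r)\le C_\theta\lambda$, the failure of (22) implies $\lambda>0$ and $r^{1/2}/\lambda\to0$. Using (21) for the last bound, we have
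$$[v]_r\le1,\qquad \frac{r|c|}\lambda\le r^{1/4}\to0,\qquad \frac{r[f]_r}\lambda\to0,\qquad r[Dv]_{r/2}\le C.\tag{23}$$
Far enough along the sequence, $C$ is independent of $\theta$.

Let $p$ be $g(0)$-normal coordinates at $x$ divided by $r$, and let $\sigma$ be time measured from $s$ and divided by $r^2$. Write $Z_\rho=\{|p|<\rho,\ -\rho^2<\sigma\le0\}$. Along a subsequence, the metrics $r^{-2}g$ converge, with their spatial derivatives, to a constant metric $g_\infty$. Its ellipticity constants depend only on the flow. Let $\Delta_\infty$ be its Laplacian.

Let $W(p,\sigma)$ equal, on $\Phi(K)$, the mean of $v_F$ over $F\subset K$. By (23), $W$ is bounded in $L^2(Z_{2/5})$, and
$$\|W(\cdot+\xi,\cdot)-W\|_{L^2(Z_{1/3})}\lesssim|\xi|+h/r\qquad(|\xi|\le1/20).\tag{24}$$
Indeed, for $|\xi|\le h/r$ the difference on $\Phi(K)$ is at most $Ch\,\overline{|Dv|}_K$. A larger shift is a sum of such shifts.

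For $\chi\in C_c^\infty(\{|p|<1/3\})$, viewed as a function on $M$, put
$$I(\chi)(\sigma)=r^{-n}\sum_Fm_Fv_F\,\chi(x_F).$$
With errors measured in $L^2(-1/9,0)$, we have
$$I(\chi)=\int W\chi\,d\mathrm{vol}_{g_\infty}+o(1),\qquad\frac d{d\sigma}I(\chi)=I(\Delta_\infty\chi)+o(1).\tag{25}$$
The first relation follows from $\mu_K=(1+O(h))\operatorname{vol}\Phi(K)$. For the second, test (19) with $\chi_h$ and multiply by $r^{2-n}/\lambda$. The errors are as follows.

- The right side of (19) contributes $O\big(r[f]_r/\lambda+r|c|/\lambda+r[v]_r+r^2[Dv]_{r/2}\big)$, which is $o(1)$.
- By Lemma 4 and $\|\chi\|_{i,K}\lesssim r^{-i}$, replacing $a(v,\chi_h)$ by $-\sum_Fm_Fv_F\Delta\chi(x_F)$ costs $O(h/r)$.
- The terms containing $\dot m_F$ cost $O(r^2)$.
- Finally, $r^2\Delta\chi\to\Delta_\infty\chi$ uniformly.

By (25), each $I(\chi)$ is bounded in $H^1(-1/9,0)$, so $\int W\chi$ is precompact in $L^2(-1/9,0)$. By Arzelà–Ascoli, the spatial mollifications of $W$ at any fixed small scale are then precompact in $L^2(Z_{1/4})$. By (24), so is the sequence $W$ itself.

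A subsequence thus converges in $L^2(Z_{1/4})$ to a limit $W_\infty$ of norm at most $C$. By (25), $\partial_\sigma W_\infty=\Delta_\infty W_\infty$. Interior estimates for the heat equation show that $b=W_\infty(0,0)$ satisfies $|b|\le C$, and that $|W_\infty-b|\le C\theta$ on $Z_{2\theta}$.

On $\Phi(K)$ we have $|v_F-W|\le h|Dv|_K$, and $h[Dv]_{r/2}\to0$. Hence $\limsup[v-b]_{\theta r}\le C_*\theta$, with $C_*$ independent of $\theta$. Using the constant $c+\lambda b$ in $\Psi(\theta r)$ gives
$$\limsup\Psi(\theta r)/\lambda\le C_*\theta+\theta^{3/4}.$$
Choose $\theta$ so that the right side is less than $\theta^{2/3}$. This is a contradiction, and (22) follows.

*Step 4: iteration.* Let $h\le\delta^2$, and consider the radii $r_i=\theta^i\delta$ with $r_i\ge h/\delta$. By (20), $\Psi(r_0)\lesssim1$. Since $\theta^{2/3}<\theta^{1/2}$, iterating (22) gives $\Psi(r_i)\lesssim r_i^{1/2}$.

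The minimizers $c^{(i)}$ satisfy $|c^{(0)}|\lesssim1$ and
$$|c^{(i+1)}-c^{(i)}|\lesssim\Psi(r_i)+\Psi(r_{i+1}).$$
They are therefore uniformly bounded. So the right side of (21), with $r=r_i$ and $c=c^{(i)}$, is $O(r_i^{1/2})$.

This bounds $r^{1/2}[Du]_r$ for $r=r_i/2$, and by inclusion for all $h\le r\le\delta/2$. Larger radii are covered by (20). The smallest $r_i$ is comparable to $h$. For that radius and $x=y_K$, the first term of (21) gives $|u(s)|_K\le|c^{(i)}|+Ch^{1/2}\lesssim1$. ∎

## 6. Proof of Theorem 1

### The differential equation

By (4), at $t=0$ we have $|\eta|+|u|\lesssim h^2$ and $|j|+|Du|\lesssim h$. So (9) holds strictly at $t=0$. Let $[0,t^*]\subset[0,T]$ be the maximal interval on which the solution exists and satisfies (9). It is closed, because (9) keeps $(q,R)$ in a compact set on which (3) is smooth. For $t\le t^*$ put
$$H(t)=\sup_{[0,t]}\max_F|u_F|+\|Du\|_t .$$

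By (10), $u-u(0)$ satisfies (19) with a fixed $\Lambda$ and with $f=C(h+z+h^{1/2}|Du|)$. Proposition 6 gives $H(t)\lesssim h+\|z\|_t+h^{1/2}H(t)$. For small $h$, therefore,
$$H(t)\lesssim h+\|z\|_t.\tag{26}$$
By (11), (17), (18) and (26),
$$\|z\|_t\lesssim h+\int_0^t\|E\|_s\,ds\lesssim h+\int_0^t\|z\|_s\,ds .$$
Gronwall's inequality gives $\|z\|_t+H(t)\lesssim h$, and hence $\|E\|_t\lesssim h$.

In particular, $\max|u_F|\lesssim h$. Then (12) and Gronwall's inequality give $\max|\eta_K|\lesssim h$. Finally, (11), (17) and (18) give
$$\max|j_F|\lesssim h+h^{-1/2}\|E\|_t\lesssim h^{1/2}.$$

None of these constants depends on $t^*$. For small $h$, (9) thus holds strictly at $t^*$, so $t^*=T$. The bounds on $\eta$ and $u$ give (5). The bound on $j$ and (14) give (6).

### The Euler scheme

Let $\varepsilon=\tau/h^2\le1$ and $t_k=k\tau$. Define the errors and $t^*$ using the piecewise linear interpolant of the iterates. Lemma 5 concerns a single instant and uses only the first derivatives of $(q,R)$. It therefore holds for the right derivatives at each $t_k<t^*$.

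On $[t_k,t_{k+1})$, the derivatives $\dot q=O(h^2)$ and $\dot R=O(h^{-2})$ are constant. By Lemma 3(c), the second time derivatives of $u,\eta,j$ are $O(h^{-1})$ there. Their first derivatives thus differ by $O(h)$ from their values at $t_k$.

Set $S_K(t)=\bar E_K(t_k)$ on this interval, so that $S_K\ge h$. Then (11) holds with $S_K$ on the right, and (12) holds with its right side evaluated at $t_k$. Testing (10) with the indicator of one facet gives $|\dot u|_K\lesssim h^{-1}S_K$. Consequently,
$$|z_K(t)-z_K(t_k)|+|u(t)-u(t_k)|_K+\big|D\big(u(t)-u(t_k)\big)\big|_K\lesssim\varepsilon S_K.\tag{27}$$
By (17), $\|S\|_t\lesssim\|E\|_t+\varepsilon\|S\|_t$. Hence $\|S\|_t\lesssim\|E\|_t$ for small $\varepsilon$.

The masses $m_F$ and the cell forms in $a$ change by a relative amount $O(\tau)$ in one step. Together with (27), this shows that (10) holds at time $t$ with $A_K$ and $E_K$ increased by $\varepsilon S_K$. Proposition 6 now gives
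$$H(t)\lesssim h+\|z\|_t+(h^{1/2}+\varepsilon)H(t).$$
For $\varepsilon\le c_0$ small, this is (26). Since $\|S\|_t\lesssim\|E\|_t$, the rest of the argument is unchanged. ∎

### Proof of Corollary 2

(a) By (5) and Lemma 3(a,d), $g_K=\Phi^*g(t)+O(h)$ on every cell.

(b) By (6) and Lemma 3(b), each cell of the chain contributes a factor $\mathrm{Id}+O(h^{3/2})$ to the comparison of the two transports.

(c) For $T<T_{\max}$, Theorem 1 gives
$$\max_F|R_F|_{g_{K_F}}=\max_M|\mathrm{Rm}|+O(h)$$
uniformly on $[0,T]$. If $\Lambda>\max_{M\times[0,T]}|\mathrm{Rm}|$, then $T_h(\Lambda)\ge T$ for small $h$.

Conversely, $|\mathrm{Rm}|$ is unbounded as $t\to T_{\max}$ [9, Theorem 14.1]. For each $\Lambda$ there is thus a $T'<T_{\max}$ with $\max_M|\mathrm{Rm}(T')|>\Lambda$. Then $T_h(\Lambda)\le T'$ for small $h$. ∎
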